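\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Abb}{{\mathbb A}}
\newcommand{\Fbb}{{\mathbb F}}
\newcommand{\Gbb}{{\mathbb G}}
\newcommand{\Lbb}{{\mathbb L}}
\newcommand{\Pbb}{{\mathbb P}}
\newcommand{\Qbb}{{\mathbb Q}}
\newcommand{\Ubb}{{\mathbb U}}
\newcommand{\Zbb}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\sO}{{\mathsf O}}
\newcommand{\sE}{{\mathsf E}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\ket}[1]{\left|#1\right\rangle}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\qede}{\hfill$\lrcorner$}
\DeclareMathOperator{\Sym}{Sym}
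\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}

\title[Graph hypersurfaces and bounded Tate twists]{Graph hypersurfaces are
universal up to a Tate twist bounded by the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Belkale and Brosnan proved that graph hypersurfaces generate the Grothendieck ring
of varieties once all classes $\Lbb^n-\Lbb$ are inverted. Aluffi and Marcolli showed
that modulo $\Lbb$ they generate only the integers. We prove that these two
statements are separated by a Tate twist which depends on the dimension alone: if
$V$ is a scheme of finite type over $\Zbb$ with fibers of dimension at most $d$, then
$\Lbb^{200(d+12)}[V]$ is an integer combination of classes of graph hypersurfaces.
Nothing is inverted.

In particular, curves of every genus are detected by the point counts of graph
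hypersurfaces modulo one fixed power of $q$, and occur in their cohomology with one
fixed twist. The theorem also answers a question of Aluffi and Marcolli.

The main tool is the Steinberg module of a symplectic group, in which integrating
over an affine space produces a sign rather than a power of $\Lbb$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

\subsection{}
Let $\Gamma$ be a finite graph with $n$ edges. Its {\em graph hypersurface\/}
$X_\Gamma\subseteq\Pbb^{n-1}_\Zbb$ is defined by the polynomial
\[
\Psi_\Gamma=\sum_T\prod_{e\notin T}t_e\quad,
\]
the sum being over the maximal spanning forests of $\Gamma$. Feynman amplitudes are
periods attached to these hypersurfaces (\cite{BEK}), so one would like to know how far
their geometry is controlled by the combinatorics of $\Gamma$.

Aluffi and Marcolli approached this problem through two `algebro-geometric Feynman
rules', given by Chern classes and by Grothendieck classes (\cite{AM1}). For both there
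are deletion-contraction formulas (\cite{Alu}, under two conditions on the edge, and
\cite{AM2}), and in both cases the formula involves the intersection
$X_{\Gamma\smallsetminus e}\cap X_{\Gamma/e}$, which is not attached to a graph. For the
class $\Ubb(\Gamma)$ of the complement of the affine cone $\hat X_\Gamma$, and an edge $e$
which is not a bridge or a loop, the formula reads
\[
\Ubb(\Gamma)=\Lbb\cdot[\Abb^{n-1}\smallsetminus(\hat X_{\Gamma\smallsetminus e}\cap
\hat X_{\Gamma/e})]-\Ubb(\Gamma\smallsetminus e)\quad,
\]
where $\Lbb=[\Abb^1]$. The non-combinatorial term thus carries a factor of $\Lbb$. This
paper is concerned with how much geometry it contributes, and at which powers of~$\Lbb$.

\subsection{}
Let $K$ be the Grothendieck ring of schemes of finite type over $\Zbb$, and let
$R\subseteq K$ be the subgroup generated by the classes $[X_\Gamma]$. Two answers are
known, and they point in opposite directions.

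Belkale and Brosnan \cite{BB} disproved Kontsevich's conjecture that
$\#X_\Gamma(\Fbb_q)$ is a polynomial in $q$, by showing that for every $V$ there is a
product $s$ of classes $\Lbb^j-\Lbb$ such that $s\,[V]\in R$. The multiplier $s$ depends
on equations for $V$, and no bound is given for the power of $\Lbb$ dividing it. So their
theorem does not say which varieties are visible modulo a given power of $\Lbb$.

The low powers of $\Lbb$ are the ones known to be related to Feynman periods, and there
graph hypersurfaces look very special. Aluffi and Marcolli \cite{AM3} proved that $R$
reduces to $\Zbb$ modulo $\Lbb$. They called the contrast with \cite{BB} a dichotomy, and
asked whether inverting $\Lbb$ alone makes graph hypersurfaces generate the Grothendieck
ring. Point counts modulo $q^3$ are governed by the $c_2$-invariant (\cite{Sch},
\cite{BS1}). Brown and Schnetz found that it may be modular, but their extensive
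computations produced only forms of level at most $17$ (\cite{BS2}). One could reasonably
expect that only special varieties occur modulo each fixed power of $\Lbb$, and that more
complicated curves require higher and higher powers.

\subsection{}
Our main result shows that this is not so. For $d\ge0$, let
\[
k(d)=\lceil\sqrt{d+12}\,\rceil\quad,\quad c(d)=16\,(2k(d)+3)^2\quad.
\]
Then $c(d)<200(d+12)$, and $c(d)=1936$ for $d\le4$.

\begin{theorem}\label{main}
Let $V$ be a scheme of finite type over $\Zbb$, with fibers of dimension at most $d$.
Then there are graphs $\Gamma_i$ and integers $n_i$ such that
\[
\Lbb^{c(d)}\,[V]=\sum_i n_i\,[X_{\Gamma_i}]\qquad\text{in $K$.}
\]
\end{theorem}

The exponent does not depend on the number, degrees or coefficients of the equations
of $V$. Some power of $\Lbb$ is necessary, by \cite{AM3}. The question of Aluffi and
Marcolli has an affirmative answer as a special case.

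\begin{corol}\label{cor}
\begin{enumerate}
\item For every curve $V$ over $\Zbb$ there are graphs $\Gamma_i$ and integers $n_i$ such
that $q^{1936}\,\#V(\Fbb_q)=\sum n_i\,\#X_{\Gamma_i}(\Fbb_q)$ for all $q$. In particular,
the point counts of graph hypersurfaces modulo $q^{1937}$ determine those of all curves
modulo $q$.
\item Let $V$ be a smooth projective variety of dimension $d$ over $\Qbb$, and let $M$ be
a simple subquotient of $H^i(V)$, as a Hodge structure or as an $\ell$-adic Galois
representation. Then $M(-c(d))$ is a subquotient of $H^*(X_\Gamma)$ for some graph $\Gamma$.
\end{enumerate}
\end{corol}

For example, every newform of weight $2$ occurs in a graph hypersurface with the same
twist, whatever its level.

\subsection{}
Theorem~\ref{main} is the conjunction of two statements, one at $\Lbb=0$ and one away
from it. Let $S\subseteq\Zbb[\Lbb]$ be the multiplicative set of polynomials with constant
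term $\pm1$. The first statement is the heart of the paper.

\begin{theorem}\label{local}
For $V$ as in Theorem~\ref{main} there is an $s\in S$ such that
$s\,\Lbb^{c(d)}[V]\in R$. Only graphs of pathwidth at most $12\,(2k(d)+3)$ are needed.
\end{theorem}

\begin{theorem}\label{away}
For every $V$ of finite type over $\Zbb$ there is an $M$ such that $\Lbb^M[V]\in R$.
\end{theorem}

\subsection{}
The difficulty in Theorem~\ref{local} is the following. Encoding equations in a graph
introduces many auxiliary variables, and each one that is integrated out tends to
contribute a factor of $\Lbb$. We use long graphs of fixed width $m$, whose transfer
matrices lie in $\Sp_{2m}$, and let these matrices act on the Steinberg module. There an
affine space of auxiliary variables, suitably placed, contributes only $\pm1$. We show that
the operators obtained from graphs can store about $m^2/64$ variables in this module and
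perform arbitrarily long computations with them. A power of $\Lbb$ is needed just once, to
close up the graph, and it depends only on $m$.

Several ingredients are borrowed. The passage from graphs to symmetric matrices is due to
Stanley \cite{Sta}. Detecting the corank of a matrix by bordering it, with MacWilliams'
count \cite{Mac}, is an idea of \cite{BB}. The relation between electrical networks and
symplectic groups is studied in \cite{LP}. Section~\ref{stein} transcribes classical facts
on the Steinberg representation (\cite{Stein}, \cite{Sol}) to the Grothendieck ring, and
Lemma~\ref{hecke} plays a role similar to that of Hida's ordinary projector. In
\S\ref{denoms} we use the star-triangle transformation, Valiant's determinantal
representation of polynomials \cite{Val}, and an elementary substitute for the motivic
Fourier transform of \cite{CL}. We do not use the theorem of \cite{BB}, or Mn\"ev's theorem.

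\subsection{}
In \S\ref{matrices} we fix conventions and relate $R$ to symmetric matrices. The Steinberg
module is introduced in \S\ref{stein}, and linked with graphs in \S\ref{transfer}.
Theorem~\ref{local} is proved in \S\ref{computing}. Theorem~\ref{away} is proved in
\S\ref{denoms}, which depends only on \S\ref{matrices}. In \S\ref{concl} we deduce
Theorem~\ref{main} and its corollary, and indicate what remains open.


\section{Graph hypersurfaces and symmetric matrices}\label{matrices}

\subsection{}
All schemes are of finite type over $\Zbb$. We write $K(X)$ for the Grothendieck ring of
$X$-schemes, and view its elements as functions on $X$: the value of $[Y\to X]$ at a point
is the class of the fiber, over the residue field. We denote by $\one[\cdots]$ the indicator
function of a constructible condition, and by $\int_X$ the map $K(X)\to K$ which forgets
the morphism to $X$.

A function whose values all vanish is zero. Indeed, a relation over a generic point involves
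finitely many schemes and morphisms, so it spreads to an open set, and one concludes by
Noetherian induction. Hence integrals may be computed one variable at a time, with the other
variables taking fixed values in an arbitrary field $\kappa$. We do so without further
comment.

The group $R$ contains $1$, the class for two parallel edges. It is a
$\Zbb[\Lbb]$-module: if $\Gamma$ is not a forest, adding a disjoint edge replaces
$X_\Gamma$ by a cone, of class $\Lbb[X_\Gamma]+1$. We write $a\in S^{-1}R$ if $sa\in R$ for
some $s\in S$, and $a\in R[\Lbb^{-1}]$ if $\Lbb^Ma\in R$ for some $M$.

\subsection{}
Let $\Sym_n$ be the space of symmetric $n\times n$ matrices, $n\ge1$. Let $e_1,\dots,e_n$
be the standard basis, and put $e_0=0$. The {\em edge matrices\/} are
$Q_{ij}=(e_i-e_j)(e_i-e_j)^{T}$, for distinct $i,j\in\{0,\dots,n\}$. For integral symmetric
matrices $Q_0,\dots,Q_p$ let
\[
\Ubb(Q_0;Q_1,\dots,Q_p)=\big[\{t\in\Abb^p:\det(Q_0+\textstyle\sum t_aQ_a)\ne0\}\big]\quad.
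\]

\begin{lemma}\label{graphs}
If $Q_1,\dots,Q_p$ are edge matrices, and $Q_0$ is zero or an edge matrix, then
$\Ubb(Q_0;Q_1,\dots,Q_p)\in R$.
\end{lemma}

\begin{proof}
For a connected graph $\Gamma$ with $l\ge1$ edges, let $U_\Gamma\subseteq\Pbb^{l-1}$ be
the complement of $X_\Gamma$ and of the coordinate hyperplanes. Setting the variables of a
set $F$ of edges to zero in $\Psi_\Gamma$ gives $\Psi_{\Gamma/F}$ if $F$ is acyclic, and $0$
otherwise. So $[\Pbb^{l-1}\smallsetminus X_\Gamma]=\sum_F[U_{\Gamma/F}]$, summed over the
proper acyclic subsets $F$, and $[U_\Gamma]\in R$ by induction on $l$.

Now stratify $\Abb^p$ according to which $t_a$ vanish. On each stratum, the edges which
appear with nonzero coefficient form a graph $\Gamma$ on $\{0,\dots,n\}$, and the
determinant is $\sum_T\prod_{e\in T}t_e$ by the matrix-tree theorem. It vanishes if $\Gamma$
is disconnected. Otherwise $t_e\mapsto1/t_e$ identifies the locus where it is nonzero with
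$\Gbb_m\times U_\Gamma$ if $Q_0=0$, and with $U_\Gamma$ if $Q_0\ne0$.
\end{proof}

\begin{remark}\label{apex}
Consider the symmetric matrices with arbitrary diagonal, in which each off-diagonal entry is
prescribed to be zero, nonzero, or arbitrary. The class of the invertible ones lies in $R$.
Indeed, inclusion-exclusion removes the conditions `nonzero', and we apply
Lemma~\ref{graphs} to all the $Q_{0i}$ together with the $Q_{ij}$ for the arbitrary entries.
The proof uses only minors of the graph formed by these edges.
\qede\end{remark}

\subsection{}
Let $\sigma_n$ be the class of the invertible matrices in $\Sym_n$, with $\sigma_0=1$.

\begin{lemma}\label{border}
Let $H\in\Sym_n(\kappa)$ have corank $\rho$. Let $I$ be a set of $l$ indices such that the
projection $\ker H\to\kappa^I$ is injective. Consider the pairs $(P,Q)$, where $Q\in\Sym_j$
and $P$ is an $n\times j$ matrix supported in the rows $I$. Those for which
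$\mat{H}{P}{P^T}{Q}$ is invertible have class
\[
\Lbb^{lj}\,\sigma_{j-\rho}\prod_{i=0}^{\rho-1}(\Lbb^{j-i}-1)
\]
if $\rho\le j$, and there are none if $\rho>j$.
\end{lemma}

\begin{proof}
Split $H$ as $0\oplus H'$ with $H'$ invertible, and take the Schur complement of $H'$. After
a translation of $Q$ we are left with $\mat{0}{P_0}{P_0^T}{Q}$, where the $\rho\times j$
matrix $P_0$ is the restriction of $P$ to $\ker H$. This is invertible if and only if $P_0$
has rank $\rho$ and $Q$ is nondegenerate on $\ker P_0$. The linear map $P\mapsto P_0$ is onto
by hypothesis. So the class is
\[
\Lbb^{(l-\rho)j}\cdot\prod_{i=0}^{\rho-1}(\Lbb^j-\Lbb^i)\cdot
\Lbb^{\rho j-\binom\rho2}\sigma_{j-\rho}\quad,
\]
as stated.
\end{proof}

Taking for $H$ a $1\times1$ matrix gives
$\sigma_n=\Lbb^{n-1}\big((\Lbb-1)\sigma_{n-1}+(\Lbb^{n-1}-1)\sigma_{n-2}\big)$ for $n\ge2$.
Hence $\sigma_n\in\Zbb[\Lbb]$, and
\[
\sigma_1=\Lbb-1\quad,\quad\sigma_2=\Lbb^2(\Lbb-1)\quad,\quad
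\sigma_3=\Lbb^2(\Lbb-1)(\Lbb^3-1)\quad.
\]


\section{The Steinberg module}\label{stein}

\subsection{}
In this section $G$ is $\Sp_{2m}$ or $\GL_n$, with a Borel subgroup $B$, Weyl group $W$,
and flag scheme $\cB=G/B$ with base point $F^0$. Let $w_0\in W$ be the longest element, and
$N=\ell(w_0)$. The relative position of two flags is defined by $\delta(gF^0,g'F^0)=v$ if
$g^{-1}g'\in BvB$. Flags in position $w_0$ are {\em opposite.\/} If $U$ is the unipotent
radical of $B$, $U^-$ is its opposite, and $U_v=U\cap vU^-v^{-1}$, then $u\mapsto uvF^0$
identifies $U_v\cong\Abb^{\ell(v)}$ with the set of flags $F$ with $\delta(F^0,F)=v$.

Each simple reflection $s$ gives a $\Pbb^1$-bundle $\pi_s:\cB\to G/P_s$, whose fibers are
called {\em panels.\/} We define
\[
\St=K(\cB)\Big/\sum_s\pi_s^*K(G/P_s)\quad,
\]
and write $\int_Y\ket{F_y}$ for the image in $\St$ of a family $Y\to\cB$, $y\mapsto F_y$.
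A family $Y\to G$ acts on $\St$ by $\ket F\mapsto\int_Y\ket{g_yF}$, since the maps $\pi_s$
are equivariant. A function $f\in K(\cB)$ is {\em harmonic\/} if its integral over every
panel vanishes. In this case $\int_Y\ket{F_y}\mapsto\int_Yf(F_y)$ is a well-defined
$K$-linear map $\St\to K$.

\begin{lemma}\label{cell}
For every family of flags $F$, and every $v\in W$,
\[
\int_{\delta(F,F')=v}\ket{F'}=(-1)^{\ell(v)}\ket F\quad.
\]
Likewise, $\int_{\delta(F,F')=v}f(F')=(-1)^{\ell(v)}f(F)$ if $f$ is harmonic.
\end{lemma}

\begin{proof}
If $v$ is a simple reflection, then $F$ and the flags $F'$ together make up a panel. If
$\ell(vs)=\ell(v)+1$, the flags $F''$ with $\delta(F,F'')=vs$ correspond isomorphically to
the pairs $(F',F'')$ with $\delta(F,F')=v$ and $\delta(F',F'')=s$. Both statements follow
by induction.
\end{proof}

For $G=\Sp_2$ the lemma says that $\int_{t\in\Abb^1}\ket t=-\ket\infty$. This is the
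mechanism by which auxiliary variables will be removed at no cost in $\Lbb$.

\subsection{}
Define
\[
\phi(F,F')=(-\Lbb)^{N-\ell(\delta(F,F'))}\quad.
\]
This function is symmetric, and equals $1$ on opposite flags. It is harmonic in $F$: a panel
consists of one flag at some distance $\ell$ from $F'$, and an affine line of flags at
distance $\ell+1$.

For $j\ge0$, let $h_j(F,F')$ be the class of the scheme of chains
$F=F_0,F_1,\dots,F_j=F'$ in which consecutive flags are opposite.

\begin{lemma}\label{hecke}
There is an $s\in S$ such that $s\,\phi$ is a $\Zbb[\Lbb]$-linear combination of the
functions $h_j$.
\end{lemma}

\begin{proof}
Under convolution, the functions $T_v=\one[\delta=v]$ on $\cB\times\cB$ satisfy
$T_vT_s=T_{vs}$ if $\ell(vs)>\ell(v)$, and $T_s^2=(\Lbb-1)T_s+\Lbb T_1$. We have
$h_j=T_{w_0}^j$ and $\phi=\sum(-\Lbb)^{N-\ell(v)}T_v$. So it suffices to argue in the
Iwahori-Hecke algebra of $W$, with $\Lbb$ an indeterminate.

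This algebra is split semisimple over $\Qbb(\Lbb^{1/2})$, with simple modules indexed by the
irreducible characters $\chi$ of $W$. By a theorem of Springer (\cite{GP}, Theorem~9.2.2),
$T_{w_0}^2$ acts on the module of $\chi$ as the scalar $\Lbb^{f_\chi}$, where $f_\chi$ is the
integer
\[
f_\chi=N+\sum_{t}\chi(t)/\chi(1)\quad,
\]
the sum running over the $N$ reflections of $W$. Thus $0\le f_\chi\le2N$, and $f_\chi=0$
only for the sign character. Consequently $p=\prod_{f=1}^{2N}(T_{w_0}^2-\Lbb^f)$ kills every
simple module other than the sign module. So does $\phi$, because $T_s\phi=-\phi$ for
all~$s$. On the sign module, $p$ and $\phi$ act by $\prod(1-\Lbb^f)$ and
$(-1)^N\sum_v\Lbb^{\ell(v)}$ respectively. Hence
\[
\prod_{f=1}^{2N}(1-\Lbb^f)\cdot\phi=(-1)^N\Big(\sum_v\Lbb^{\ell(v)}\Big)\cdot p\quad.
\qedhere
\]
\end{proof}


\section{Transfer matrices}\label{transfer}

\subsection{}
From now on $\St$ refers to $G=\Sp_{2m}$. For $Z\in\Sym_m$ and $M\in\GL_m$, let
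\[
\nu(Z)=\begin{pmatrix}1&Z\\0&1\end{pmatrix}\quad,\quad
\mu(M)=\begin{pmatrix}M&0\\0&M^{-T}\end{pmatrix}\quad,\quad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}\quad.
\]
We take for $B$ the group of all $\nu(Z)\mu(M)$ with $M$ upper triangular. The matrix $J$
represents $w_0$, and we put $F^-=JF^0=J^{-1}F^0$.

A {\em pattern\/} is a subscheme $\cM$ of the space of $m\times m$ matrices, defined by
prescribing each entry to be zero, nonzero, or arbitrary, all of whose points are
invertible. Patterns are stable under multiplication by the diagonal torus.

Given patterns $\cM_1,\dots,\cM_r$, let $Y=\prod_i(\Sym_m\times\cM_i)$. For a point
$(Z_i,M_i)_i$ of $Y$ define
\[
\tau_i=\nu(-Z_i)\,\mu(M_i)\,J\quad,\quad g=\tau_1\cdots\tau_r\in G\quad.
\]
We call the $i$-th factor a {\em layer.\/} In the next two statements the power of $\Lbb$
is independent of $r$.

\begin{lemma}\label{close}
If $r\ge3$, then $\Lbb^{4m^2}\int_Y\one[g=1]\in S^{-1}R$.
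\end{lemma}

\begin{proof}
Let $H\in\Sym_{rm}$ have blocks $H_{i,i}=Z_i$, $H_{i,i+1}=M_i$, $H_{i+1,i}=M_i^T$, with
indices modulo $r$, and no other nonzero blocks. A vector $(x_1,\dots,x_r)$ is in $\ker H$
if and only if $M_{i-1}^Tx_{i-1}+Z_ix_i+M_ix_{i+1}=0$ for all $i$. In terms of
$y_i=M_{i-1}^Tx_{i-1}$, this says that
\[
\binom{y_i}{x_i}=\tau_i\binom{y_{i+1}}{x_{i+1}}\quad.
\]
Hence $\ker H\cong\ker(g-1)$, and a vector of $\ker H$ is determined by its $2m$ coordinates
$(x_1,x_2)$. Let $N_\rho$ be the class of the locus in $Y$ where $H$ has corank $\rho$. The
integral in the statement is $N_{2m}$.

Border $H$ as in Lemma~\ref{border}, with $j\le2m$ new rows and columns and with $I$ the set
of these $2m$ coordinates. By Remark~\ref{apex}, the class of the invertible bordered matrices
lies in $R$. By Lemma~\ref{border}, this class is
\[
\Lbb^{2mj}\sum_{\rho\le j}a_{j\rho}N_\rho\quad,\qquad\text{with }
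a_{j\rho}\in\Zbb[\Lbb]\text{ and }a_{jj}=\prod_{i=1}^j(\Lbb^i-1)\in S\quad.
\]
By induction on $j$ we get $\Lbb^{2mj}N_j\in S^{-1}R$. Now take $j=2m$.
\end{proof}

\begin{remark}\label{width}
The graphs used in this proof have pathwidth at most $6m$. For a path decomposition, put in
every bag the vertex $0$, the bordering vertices and the first two layers, and add two
consecutive layers at a time. Passing to minors does not increase the pathwidth. These are
the only graphs used for Theorem~\ref{local}, apart from the addition of disjoint edges.
\qede\end{remark}

\begin{lemma}\label{pair}
If $r\ge2$, then $\Lbb^{4m^2}\int_Y\phi(gF^0,F^-)\in S^{-1}R$.
\end{lemma}

\begin{proof}
Append $j+1$ layers whose pattern consists of all invertible upper triangular matrices.
Their transfer matrices are $b_0J,\dots,b_jJ$, with $b_i$ ranging over $B$. Consider the
equation
\[
g\,b_0J\cdots b_jJ=1\quad.
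\]
Put $F_0=gF^0$, and $F_i=g\,b_0J\cdots b_{i-1}JF^0$ for $1\le i\le j$. Given the preceding
data, choosing $b_{i-1}$ amounts to choosing a flag $F_i$ opposite to $F_{i-1}$ and an element
of the maximal torus. The equation has a solution $b_j\in B$ if and only if $F_j=F^-$, and
the solution is then unique. So the scheme of solutions has class
\[
(\Lbb-1)^{mj}\int_Yh_j(gF^0,F^-)\quad.
\]
The statement follows from Lemmas~\ref{close} and~\ref{hecke}.
\end{proof}

\subsection{}
For a pattern $\cM$, define an operator on $\St$ by
\[
\sO_\cM\ket F=\int_{M\in\cM}\ket{\mu(M)F}\quad.
\]
We say that $\xi\in S^{-1}\St$ is {\em attainable\/} if it is an $S^{-1}\Zbb[\Lbb]$-linear
combination of elements $\sO_{\cM_1}\cdots\sO_{\cM_p}\ket{F^0}$, $p\ge1$. Let
$\Phi:S^{-1}\St\to S^{-1}K$ be integration against the harmonic function $\phi(\cdot,F^-)$.

\begin{prop}\label{attain}
If $\xi$ is attainable, then $\Lbb^{4m^2}\Phi(\xi)\in S^{-1}R$.
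\end{prop}

\begin{proof}
Let $\pi\in\GL_m$ be the order-reversing permutation matrix, and let $v\in W$ be represented
by $\mu(\pi)J$. Then $U_v=\nu(\Sym_m)$, a subgroup normalized by $\mu(\GL_m)$. By
Lemma~\ref{cell}, for every family of matrices $a\in\GL_m$,
\[
\int_{Z\in\Sym_m}\ket{\nu(Z)\mu(a\pi)JF^0}=(-1)^{\ell(v)}\ket{\mu(a)F^0}\quad.
\]
Since $J\mu(a)=\mu(a^{-T})J$, a layer with pattern $\cM$ therefore acts by
\[
\ket{\mu(a)F^0}\longmapsto(-1)^{\ell(v)}\int_{M\in\cM}\ket{\mu(Ma^{-T}\pi)F^0}\quad.
\]
Apply first a layer with the diagonal pattern, then a layer with pattern $\cM$. The result is
\[
\int_{M\in\cM}\int_{D\text{ diagonal}}\ket{\mu(MD^{-1}a)F^0}
=(\Lbb-1)^m\,\sO_\cM\ket{\mu(a)F^0}\quad.
\]
Thus $(\Lbb-1)^{mp}\,\sO_{\cM_1}\cdots\sO_{\cM_p}\ket{F^0}=\int_Y\ket{gF^0}$ for a suitable
sequence of $2p$ layers, and Lemma~\ref{pair} applies.
\end{proof}


\section{Computing in the Steinberg module}\label{computing}

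\subsection{}
Now let $m=2n$. Let $T\subseteq B_n\subseteq\GL_n$ be the subgroups of diagonal and of upper
triangular matrices, and let $C$ be the standard flag of $\GL_n$. For flags $F'=a'C$ and
$F''=a''C$ of $\GL_n$, put
\[
F'*F''=\mu(\diag(a',a''))F^0\quad.
\]
We omit $\mu$ from the notation. The first factor will hold the data, and the second will
serve as temporary storage. The next two lemmas say that we can exchange the two factors,
and that we can read and reset the second one.

\begin{lemma}\label{swap}
With $X$ ranging over all $n\times n$ matrices,
\[
\int_X\ket{\mat X110\,(F'*F'')}=(-1)^{n}\ket{F''*F'}\quad.
\]
\end{lemma}

\begin{proof}
We have $\mat X110\diag(a',a'')=\diag(a'',a')\mat1{X'}01\mat0110$, with
$X'=a''^{-1}Xa'$. For $v=\mat0110$, which has length $n^2$, the group $U_v$ consists of the
matrices $\mat1{X'}01$. Apply Lemma~\ref{cell}.
\end{proof}

For a flag $F$ of $\GL_n$, let $\alpha(F)=\sgn(v)$ if $F=vC$ for a permutation matrix $v$,
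and $\alpha(F)=0$ otherwise. A panel contains either no coordinate flag, or two with opposite
signs, so $\alpha$ is harmonic. Define
\[
\sE=\sum_{v\in S_n}\sgn(v)\,\sO_{\diag(T,\,B_nv)}\quad,\quad
P_n=\sum_{v\in S_n}\Lbb^{\ell(v)}\in S\quad.
\]

\begin{lemma}\label{read}
We have
\[
\sE\ket{F'*F''}=(\Lbb-1)^nP_n\,\alpha(F'')\int_{D\in T}\ket{DF'*C}\quad.
\]
\end{lemma}

\begin{proof}
Let $\ell_v$ be the length of $\delta(C,vF'')$, and $N'=\binom n2$. The map $b\mapsto bvF''$
is a trivial fibration of $B_n$ over a Bruhat cell of dimension $\ell_v$, with fiber
$T\times\Abb^{N'-\ell_v}$. By Lemma~\ref{cell},
\[
\int_{b\in B_n}\ket{DF'*bvF''}=(\Lbb-1)^n(-1)^{\ell_v}\Lbb^{N'-\ell_v}\ket{DF'*C}\quad.
\]
Now $\ell_v$ is also the length of $\delta(F'',v^{-1}C)$. Grouping the terms according to
this relative position, and applying Lemma~\ref{cell} to $\alpha$, we get
\begin{align*}
\sum_v\sgn(v)(-1)^{\ell_v}\Lbb^{N'-\ell_v}
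&=\sum_{u\in S_n}(-1)^{\ell(u)}\Lbb^{N'-\ell(u)}\int_{\delta(F'',F)=u}\alpha(F)\\
&=P_n\,\alpha(F'')\quad.\qedhere
\end{align*}
\end{proof}

\subsection{}
A {\em state\/} is a scheme $Y$ with an action of $T$ and an equivariant morphism
$y\mapsto A_y$ to the group of lower unitriangular $n\times n$ matrices, on which $T$ acts by
conjugation. We put
\[
\xi(Y)=\int_Y\ket{A_y^{-1}C*C}\quad.
\]
Since $DA^{-1}C=(DAD^{-1})^{-1}C$ for $D\in T$, equivariance gives
\begin{equation}\label{torus}
\int_{D\in T}\int_Y\ket{DA_y^{-1}C*C}=(\Lbb-1)^n\,\xi(Y)\quad.
\end{equation}
For $i>j$, let $e_{ij}(t)$ be the elementary matrix with $(i,j)$ entry $t$. Consider the
following operations on states.
\begin{itemize}
\item[(a)] Replace $Y$ by $Y\times\Abb^1$, with the morphism $(y,t)\mapsto A_ye_{ij}(t)$ and
the evident action of $T$. That is, add an arbitrary multiple of column $i$ to column $j$.
\item[(b)] Replace $Y$ by the locus where the $(i,j)$ entry of $A_y$ is zero, or by the locus
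where it is nonzero.
\end{itemize}

\begin{prop}\label{ops}
If $Y$ is obtained from the one-point state $\{1\}$ by finitely many operations {\rm(a)} and
{\rm(b)}, then $\Lbb^{16n^2}[Y]\in S^{-1}R$.
\end{prop}

\begin{proof}
The flag $A^{-1}C*C$ is the translate of $F^0$ by $\mu$ of a lower triangular matrix, and
such an element fixes $F^-$. So this flag is opposite to $F^-$, and $\Phi(\xi(Y))=[Y]$. By
Proposition~\ref{attain}, it suffices to show that $\xi(Y)$ is attainable. The element
$\xi(\{1\})=\ket{F^0}$ is attainable, by means of the diagonal pattern.

For (a), use the pattern of all matrices $\diag(e_{ij}(t)D,D')$, with $D,D'\in T$. By
\eqref{torus}, the corresponding operator takes $\xi(Y)$ to
$(\Lbb-1)^{2n}\,\xi(Y\times\Abb^1)$.

For (b), it suffices by subtraction to treat the locus $Y'$ where the entry is zero. Let
$\Pi$ be the scheme of invertible lower triangular matrices with $(i,j)$ entry zero. Consider
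the patterns
\[
\cM=\left\{\begin{pmatrix}A'&D_1\\D_2&0\end{pmatrix}\right\}\quad,\quad
\cM'=\left\{\begin{pmatrix}X&D_3\\D_4&0\end{pmatrix}\right\}\quad,
\]
where $A'\in\Pi$, $D_1,\dots,D_4\in T$, and $X$ is arbitrary. We have
\[
\begin{pmatrix}A'&D_1\\D_2&0\end{pmatrix}=
\begin{pmatrix}1&0\\D_2A'^{-1}&1\end{pmatrix}
\begin{pmatrix}A'&0\\0&-D_2A'^{-1}D_1\end{pmatrix}
\begin{pmatrix}1&A'^{-1}D_1\\0&1\end{pmatrix}\quad.
\]
The last factor fixes every flag $F'*F''$. When we apply $\sO_{\cM'}$, the first factor is
absorbed by a translation of $X$. Using Lemma~\ref{swap} we obtain
\[
\sO_{\cM'}\sO_\cM\ket{A^{-1}C*C}=\pm\int_{A',D_1,\dots,D_4}
\ket{D_3D_2A'^{-1}C*D_4A'A^{-1}C}\quad.
\]
Now apply $\sE$. The matrix $D_4A'A^{-1}$ is lower triangular, so
$\alpha(D_4A'A^{-1}C)$ is $1$ if $A'A^{-1}$ is diagonal, and $0$ otherwise. If $A\notin\Pi$
there are no such $A'$. If $A\in\Pi$ they form a copy of $T$, and all satisfy
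$A'^{-1}C=A^{-1}C$. By Lemma~\ref{read} and \eqref{torus},
\[
\sE\,\sO_{\cM'}\sO_\cM\,\xi(Y)=\pm(\Lbb-1)^eP_n\,\xi(Y')
\]
for some $e\ge0$. The coefficient is in $S$, so $\xi(Y')$ is attainable if $\xi(Y)$ is.
\end{proof}

\subsection{}\label{program}
It remains to see that (a) and (b) suffice for evaluating polynomials. Fix $k\ge4$, and let
$n=2k+3$. We will use states in which
\[
A_y=\begin{pmatrix}1&0\\\Theta&1\end{pmatrix}\quad,
\]
where $\Theta=(\theta_{rc})$ has rows labeled $1,\dots,k,\infty$, and columns labeled
$0,1,\dots,k,\infty$ from left to right. Besides requiring an entry of $\Theta$ to be zero or
nonzero, we can perform the following two steps.

{\em Freeing an entry.\/} The columns of $A_y$ to the right of $\Theta$ are standard basis
vectors. So (a) allows us to add a new free variable to any one entry of $\Theta$.

{\em Imposing a dependence.\/} Let $c_1,\dots,c_p$ be columns of $\Theta$ to the right of a
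column $c$. Let $I$ be a set of rows on which they are linearly independent, at every point
of $Y$. Add $t_a$ times column $c_a$ to column $c$, for each $a$, and require the entries of
column $c$ in the rows $I$ to vanish. Then add $t'_a$ times column $c_a$ to column $c$, and
require the entries $t_a+t_a'$ of the upper left block of $A_y$ to vanish. The matrix has
returned to its former value, and $t_a$, $t'_a$ are uniquely determined. So we have replaced
$Y$ by the locus where column $c$ is a linear combination of $c_1,\dots,c_p$ on the rows $I$.

Starting from $\{1\}$, free the $n-1$ entries in row $\infty$ and column $\infty$, and
require them to be nonzero. They will not be changed again. The torus $T/\Gbb_m$ acts simply
transitively on their values, so from now on $Y\cong\Gbb_m^{n-1}\times Y_1$, where $Y_1$ is
the locus on which they all equal $1$. We describe the remaining steps on $Y_1$. We can impose
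the following equations on the other entries.
\begin{itemize}
\item $\theta_{rc}=0$, by (b).
\item $\theta_{rc}=\theta_{rc'}$, by a dependence between the columns $c,c'$ on the rows
$r,\infty$. For $c'=\infty$ this is the equation $\theta_{rc}=1$.
\item $\theta_{rc}=\theta_{r'c}$, by a dependence between the columns $c,\infty$ on the rows
$r,r'$.
\item $v=x+yz$, if the submatrix with rows and columns $1,2,3$ is
\[
\begin{pmatrix}x&1&0\\y&0&1\\v&1&z\end{pmatrix}\quad,
\]
by a dependence of its first column on the other two.
\end{itemize}
If we free an entry and then impose an equation which determines it, we have assigned a new
value to this entry, without changing the scheme $Y_1$ up to isomorphism.

Call {\em registers\/} the $k^2$ entries $\theta_{rc}$ with $1\le r,c\le k$. We can assign
$0$ or $1$ to a register. We can copy any register to any other, along the route
$(r,c)\to(r,0)\to(r',0)\to(r',c')$. Reserve the nine registers displayed above for
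arithmetic. Solving the last equation for $v$ or for $x$, we can then assign to any other
register the value $a\pm bc$, where $a,b,c$ are contents of registers or the constants $0,1$.

\subsection{}
{\em Proof of Theorem~\ref{local}.\/}
Let $k=k(d)$, so that $k^2\ge(d+1)+2+9$ and $c(d)=16n^2$.

Assume first that $V\subseteq\Abb^{d+1}_\Zbb$ is defined by polynomials $f_1,\dots,f_p$.
Free $d+1$ registers, so that $Y_1=\Abb^{d+1}$. Two further registers suffice to evaluate
$f_1$: build each monomial in one of them by successive multiplications, and add it to (or
subtract it from) the other as many times as its coefficient requires. Impose that the result
be $0$, and repeat with $f_2,\dots,f_p$. At the end $Y_1\cong V$, and Proposition~\ref{ops}
gives
\[
\Lbb^{c(d)}(\Lbb-1)^{n-1}[V]\in S^{-1}R\quad.
\]

In general, $[V]$ is an integer combination of classes of closed subschemes of
$\Abb^{d+1}_\Zbb$. Indeed, suppose that $V$ is integral. Its function field has transcendence
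degree at most $d$ over the prime field, which is perfect. So it is separably generated, and
hence is generated by $d+1$ elements. These identify a dense open subset of $V$ with a locally
closed subscheme of $\Abb^{d+1}_\Zbb$. The assertion follows by Noetherian induction.

The bound on the pathwidth is Remark~\ref{width}, with $m=2n$.
\qed


\section{Removing the denominators}\label{denoms}

\subsection{}
In this section we prove Theorem~\ref{away}, so powers of $\Lbb$ no longer matter. We first
extend Lemma~\ref{graphs}, allowing two adjacent edges to carry opposite weights.

\begin{lemma}\label{tie}
Let $Q_0$ be zero or an edge matrix. Assume that each of $Q_1,\dots,Q_p$ is either an edge
matrix, or a difference $Q_{ij}-Q_{i'j}$ such that $Q_{ii'}$ is one of $Q_1,\dots,Q_p$. Then
$\Ubb(Q_0;Q_1,\dots,Q_p)\in R[\Lbb^{-1}]$.
\end{lemma}

\begin{proof}
We argue by induction on the number of differences, for matrices of all sizes at once. If
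there are none, this is Lemma~\ref{graphs}. Otherwise choose one, $Q_{ij}-Q_{i'j}$. Fix the
coefficients of all the matrices other than this one and $Q_{ii'}$, let $X$ be their
contribution (including $Q_0$), and put
\[
f(x,y)=\int_t\one[\det(X+tQ_{ii'}+xQ_{ij}+yQ_{i'j})\ne0]\quad.
\]
We need the integral of $\int_uf(u,-u)$ over the fixed coefficients.

Add a new vertex, joined to $i,i',j$ by edges of weights $\alpha,\beta,\gamma$. Let $g(x)$ be
the class of the $(t,\alpha,\beta,\gamma)$ with $\gamma\ne0$ for which the sum of
$X+tQ_{ii'}+xQ_{ij}$ and these three edges is invertible. Put $\omega=\alpha+\beta+\gamma$;
this is the new diagonal entry.

If $\omega\ne0$, taking the Schur complement replaces the three edges by a triangle, with
weights $\alpha\beta/\omega$, $u=\alpha\gamma/\omega$, $v=\beta\gamma/\omega$ on $ii'$, $ij$,
$i'j$. The first weight is absorbed by $t$. With $\rho=\omega/\gamma$, the fiber over $(u,v)$
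consists of the pairs $(\rho,\gamma)\in\Gbb_m^2$ such that $\gamma(\rho-1)=\rho(u+v)$. Its
class is $\Lbb-2$ if $u+v\ne0$, and $\Lbb-1$ if $u+v=0$.

If $\omega=0$, the matrix is invertible if and only if the form on the old vertices is
nondegenerate on the hyperplane $\gamma(z_j-z_i)=\beta(z_i-z_{i'})$; here the $z_a$ are the
coordinates, and $z_0=0$. On this hyperplane $Q_{ij}$ is a multiple of $Q_{ii'}$. So after
integration over $t$, the contribution $h$ of this case does not depend on $x$. Thus
\[
g(x)=(\Lbb-2)\int_{u,v}f(u,v)+\int_uf(x+u,-u)+h\quad,
\]
and therefore
\[
\Lbb\int_uf(u,-u)=\Lbb\,g(0)-\int_xg(x)+\int_{u,v}f(u,v)\quad.
\]
Integrate over the fixed coefficients. Each term on the right is then covered by the induction
hypothesis, the condition $\gamma\ne0$ being obtained by subtraction.
\end{proof}

\subsection{}
Let $\psi(t)=\one[t=0]-\one[t=1]$. The integral of $\psi$ composed with a nonconstant affine
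function on an affine space is zero. For a linear form $\lambda$ on $\Sym_n$, put
\[
\hat\sigma_n(\lambda)=\int_{X\in\Sym_n}\one[\det X\ne0]\,\psi(\lambda(X))\quad.
\]
In particular $\hat\sigma_n(0)=\sigma_n$.

\begin{lemma}\label{dual}
Let $Q_0,\dots,Q_p$ be as in Lemma~\ref{tie}, with $Q_0$ an edge matrix. Let $\Lambda$ be the
scheme of linear forms $\lambda$ such that $\lambda(Q_1)=\dots=\lambda(Q_p)=0$ and
$\lambda(Q_0)=-1$. Then $\int_\Lambda\hat\sigma_n(\lambda)\in R[\Lbb^{-1}]$.
\end{lemma}

\begin{proof}
Let $e=\dim\Sym_n$. Integrate the function
\[
\one[\det X\ne0]\;\psi\big(\lambda(X-Q_0-\textstyle\sum t_aQ_a)\big)
\]
over all $(X,t,\lambda)$. Integrating first over $\lambda$ gives
$\Lbb^e\,\Ubb(Q_0;Q_1,\dots,Q_p)$. Integrating first over $t$ gives $\Lbb^p$ times an integral
over the forms $\lambda$ which kill $Q_1,\dots,Q_p$. By scaling, the class of the invertible
$X$ with $\lambda(X)=z$ is the same for all $z\ne0$. So the integral over $X$ is
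$\hat\sigma_n(\lambda)$ if $\lambda(Q_0)=0$, is $-\hat\sigma_n(\lambda)$ if $\lambda(Q_0)=-1$,
and vanishes otherwise. The same computation for the list $(0;Q_0,\dots,Q_p)$ evaluates the
part with $\lambda(Q_0)=0$, and we find
\[
\Lbb^{p+1}\int_\Lambda\hat\sigma_n(\lambda)
=\Lbb^e\,\Ubb(0;Q_0,\dots,Q_p)-\Lbb^{e+1}\,\Ubb(Q_0;Q_1,\dots,Q_p)\quad.
\]
Apply Lemma~\ref{tie}.
\end{proof}

\begin{lemma}\label{gauss}
Write $X=\mat Pb{b^T}{X'}$, with $P\in\Sym_2$ and $X'\in\Sym_{n-2}$. If
$\lambda(X)=P_{12}+\lambda'(X')$, then
$\hat\sigma_n(\lambda)=-\Lbb^{n-1}\,\hat\sigma_{n-2}(\lambda')$.
\end{lemma}

\begin{proof}
Suppose that $X'$ is singular, and fix $b$. If $X'$ has corank at least $2$, the invertibility
of $X$ does not depend on $P$. If $X'$ has corank $1$, then either $X$ is never invertible, or
the condition is that $u^TPu$ differ from a given constant, for a given $u\ne0$. In each case
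the class of the admissible $(P_{11},P_{22})$ is independent of $P_{12}$, so the integral over
$P_{12}$ vanishes.

Suppose that $X'$ is invertible, and put $P'=P-bX'^{-1}b^T$. The condition is $\det P'\ne0$,
and $\lambda(X)=P'_{12}+b_1X'^{-1}b_2^T+\lambda'(X')$, where $b_1,b_2$ are the rows of $b$. The
integral over $b_2$ vanishes unless $b_1=0$, and then it contributes $\Lbb^{n-2}$. For fixed
$P'_{12}$, the admissible $(P'_{11},P'_{22})$ have class
$\Lbb^2-\Lbb+1-\Lbb\,\one[P'_{12}=0]$. So the integral over $P'$ is
$-\Lbb\,\psi(\lambda'(X'))$.
\end{proof}

\subsection{}
{\em Proof of Theorem~\ref{away}.\/}
By stratification and inclusion-exclusion, we may assume that $V\subseteq\Abb^r$ is defined by
one polynomial $h\in\Zbb[x_1,\dots,x_r]$.

Write $h$ as a sum of monomials with signs. Form a directed graph with a source and a sink,
joined by one path for each term, the paths being otherwise disjoint. Label the edges of each
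path by the variables of the monomial. Pad it with edges labeled $1$, so that its length is at
least $2$, and is even exactly when the sign is $+$. If $A$ is the labeled adjacency matrix,
then $1+A$ is unitriangular, and the entry of $(1+A)^{-1}$ from the source to the sink is $h$.
The corresponding cofactor matrix $D_0$ has determinant $\pm h$, and has corank at most $1$
everywhere. Let
\[
D(x)=\begin{pmatrix}D_0&\Xi&\underline1\\0&1_r&\underline1\\0&0&1\end{pmatrix}\quad,
\]
where $\underline1$ is a column of $1$'s, and all entries of the $a$-th column of $\Xi$ equal
$x_a$. This is an $l\times l$ matrix, say, with entries labeled $0,1,x_1,\dots,x_r$. It has
corank $1$ on $V$ and is invertible elsewhere. Moreover, any two positions with the same
nonzero label are connected by moves along rows and columns, through positions with that label.

Let $n=2l+\epsilon$, with $\epsilon\in\{0,1\}$. For an $l\times l$ matrix $D$, let $\lambda_D$
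be the form $X\mapsto\sum D_{ij}X_{i,l+j}$ on $\Sym_n$. Take $Q_0=Q_{l,2l}$, and let
$Q_1,\dots,Q_p$ consist of
\begin{itemize}
\item all edge matrices other than the $Q_{i,l+j}$ with $1\le i,j\le l$;
\item the $Q_{i,l+j}$ for the positions $(i,j)$ labeled $0$;
\item the differences $Q_{i,l+j}-Q_{i',l+j'}$ for distinct positions $(i,j)$, $(i',j')$ which
have the same label and lie in the same row or column.
\end{itemize}
This list satisfies the hypothesis of Lemma~\ref{tie}. The forms killing the first group are
exactly the $\lambda_D$, and $\lambda_D(Q_{i,l+j})=-D_{ij}$. So
$\Lambda=\{\lambda_{D(x)}\}\cong\Abb^r$, and Lemma~\ref{dual} gives
\[
\int_{x\in\Abb^r}\hat\sigma_n(\lambda_{D(x)})\in R[\Lbb^{-1}]\quad.
\]
A change of basis shows that $\hat\sigma_n(\lambda_D)$ depends only on the rank of $D$. Apply
Lemma~\ref{gauss} repeatedly. Up to a common factor $\pm\Lbb^a$, the integrand equals
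$\sigma_{2+\epsilon}$ on $V$, and $-\Lbb^{1+\epsilon}\sigma_\epsilon$ off $V$. Since
$\Zbb[\Lbb]\subseteq R$, it follows that
$(\sigma_{2+\epsilon}+\Lbb^{1+\epsilon}\sigma_\epsilon)\,[V]\in R[\Lbb^{-1}]$. For
$\epsilon=0,1$ the coefficient is
\[
\Lbb\,(\Lbb^2-\Lbb+1)\qquad\text{and}\qquad\Lbb^5(\Lbb-1)
\]
respectively. As $(\Lbb^2-\Lbb+1)-\Lbb(\Lbb-1)=1$, we conclude that $[V]\in R[\Lbb^{-1}]$.
\qed


\section{The main theorem, and some questions}\label{concl}

\subsection{}
{\em Proof of Theorem~\ref{main}.\/}
Let $c=c(d)$. By Theorems~\ref{local} and~\ref{away}, both $s\,\Lbb^c[V]$ and $\Lbb^M[V]$
belong to $R$, for some $s\in S$ and $M>c$. Since $s$ has constant term $\pm1$, there are
$a,b\in\Zbb[\Lbb]$ with $as+b\,\Lbb^{M-c}=1$. Therefore
\[
\Lbb^c[V]=a\cdot s\,\Lbb^c[V]+b\cdot\Lbb^M[V]\in R\quad,
\]
as needed.
\qed

\medskip
{\em Proof of Corollary~\ref{cor}.\/}
For (1), count points. For (2), choose a model of $V$ over $\Zbb$ with fibers of dimension at
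most $d$. Take Euler characteristics with compact support in Theorem~\ref{main}, in the
Grothendieck group of mixed Hodge structures or of Galois representations. The groups $H^i(V)$
are pure of distinct weights, so $M(-c(d))$ has nonzero multiplicity on the left. Hence it
occurs in the cohomology of one of the $X_{\Gamma_i}$.
\qed

\begin{example}
Let $V$ be a smooth projective curve over $\Qbb$. The part of weight $2c(1)+1$ in the Euler
characteristic of $s\,\Lbb^{c(1)}[V]$ is $\pm H^1(V)(-c(1))$, for any $s\in S$. So
Theorem~\ref{local} shows that every simple factor of $H^1(V)(-1936)$ occurs in the cohomology
of the hypersurface of a graph of pathwidth at most $132$, regardless of the genus of $V$. In
contrast, graphs of vertex-width at most $3$ have classes in $\Zbb[\Lbb]$ (\cite{BS1}).
\qede\end{example}

\subsection{}
We have made no attempt to optimize $c(d)$, and several questions remain. What is the smallest
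power of $\Lbb$ which works for all curves? Must the exponent grow with $d$? We do not know
whether $R$ contains the whole ideal $(\Lbb^c)$ for some $c$. Our construction stores all the
variables in a single flag, so it cannot give a bound independent of the dimension.

Finally, the graphs we use are in general neither planar nor in $\phi^4$ theory, so our results
are compatible with the conjectures of \cite{BS2} on that class. Does a bounded twist suffice
for primitive $\phi^4$ graphs as well?


\begin{thebibliography}{BEK}

\bibitem[Alu]{Alu} P.~Aluffi, {\em Chern classes of graph hypersurfaces and
deletion-contraction relations}, arXiv:1106.1447.

\bibitem[AM1]{AM1} P.~Aluffi, M.~Marcolli, {\em Algebro-geometric Feynman rules},
Int. J. Geom. Methods Mod. Phys. 8 (2011).

\bibitem[AM2]{AM2} P.~Aluffi, M.~Marcolli, {\em Feynman motives and deletion-contraction
relations}, Contemp. Math. 538 (2011).

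\bibitem[AM3]{AM3} P.~Aluffi, M.~Marcolli, {\em Graph hypersurfaces and a dichotomy in the
Grothendieck ring}, Lett. Math. Phys. 95 (2011), arXiv:1005.4470.

\bibitem[BB]{BB} P.~Belkale, P.~Brosnan, {\em Matroids, motives, and a conjecture of
Kontsevich}, Duke Math. J. 116 (2003), 147--188.

\bibitem[BEK]{BEK} S.~Bloch, H.~Esnault, D.~Kreimer, {\em On motives associated to graph
polynomials}, Comm. Math. Phys. 267 (2006).

\bibitem[BS1]{BS1} F.~Brown, O.~Schnetz, {\em A K3 in $\phi^4$}, Duke Math. J. 161 (2012),
arXiv:1006.4064.

\bibitem[BS2]{BS2} F.~Brown, O.~Schnetz, {\em Modular forms in quantum field theory},
Commun. Number Theory Phys. 7 (2013), arXiv:1304.5342.

\bibitem[CL]{CL} R.~Cluckers, F.~Loeser, {\em Constructible exponential functions, motivic
Fourier transform and transfer principle}, Ann. of Math. 171 (2010).

\bibitem[GP]{GP} M.~Geck, G.~Pfeiffer, {\em Characters of finite Coxeter groups and
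Iwahori-Hecke algebras}, Oxford University Press, 2000.

\bibitem[LP]{LP} T.~Lam, P.~Pylyavskyy, {\em Electrical networks and Lie theory},
Algebra Number Theory 9 (2015).

\bibitem[Mac]{Mac} J.~MacWilliams, {\em Orthogonal matrices over finite fields},
Amer. Math. Monthly 76 (1969).

\bibitem[Sch]{Sch} O.~Schnetz, {\em Quantum field theory over $\Fbb_q$},
Electron. J. Combin. 18 (2011), arXiv:0909.0905.

\bibitem[Sol]{Sol} L.~Solomon, {\em The Steinberg character of a finite group with
$BN$-pair}, in: Theory of finite groups, Benjamin, 1969.

\bibitem[Sta]{Sta} R.~Stanley, {\em Spanning trees and a conjecture of Kontsevich},
Ann. Comb. 2 (1998).

\bibitem[Ste]{Stein} R.~Steinberg, {\em Prime power representations of finite linear groups
II}, Canad. J. Math. 9 (1957).

\bibitem[Val]{Val} L.~Valiant, {\em Completeness classes in algebra}, Proc. 11th ACM
Symposium on Theory of Computing, 1979.

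\end{thebibliography}

\end{document}
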